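\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Failure of Ribe's theorem in quasi-Banach spaces]
{Failure of Ribe's theorem for Lipschitz isomorphisms of quasi-Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1976, M. Ribe proved that the metric structure of a Banach space determines its finite-dimensional subspaces up to a constant. The averaging and differentiation arguments that linearize Lipschitz maps are known to break down without local convexity, and it is natural to ask whether their conclusion survives. We show that it does not, even for Lipschitz isomorphisms of distortion close to one. For \emph{every} quasi-Banach space $X$ there is a quasi-Banach space $Z$ of cotype $2$ that is Lipschitz isomorphic to $Z\oplus X$. The reason is that, for $0<p<1$, the Lipschitz-free $p$-space over an arbitrary metric space has cotype $2$, and its locally convex subspaces are crudely finitely representable in $\ell_p$. Both facts come from a duality theorem of Kantorovich--Rubinstein type whose test functions take values in $L_p$. As a by-product we obtain a separable $p$-Banach space of cotype $2$ that contains every separable metric space isometrically.
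\end{abstract}

\maketitle

\section{Introduction and background}\label{intro}

Let $f$ be a Lipschitz map from a finite-dimensional normed space into a Banach space. The averages of $f$ over the translates of a small cube form a differentiable function that is uniformly close to $f$ and, by convexity, has no larger Lipschitz constant. Its derivatives are linear maps, and the fundamental theorem of calculus ties them to the increments of $f$. This is one of the basic ways of extracting linear information from a metric hypothesis.

The information obtained is local. A space $X$ is \emph{crudely finitely representable} in $Y$ if there is a constant $C$ such that every finite-dimensional subspace of $X$ is $C$-isomorphic to a subspace of $Y$.

\begin{thm}[Ribe \cite{Ribe}, Heinrich and Mankiewicz \cite{HM}]\label{ribe}
Let $X$ and $Y$ be Banach spaces. If $X$ is uniformly homeomorphic to $Y$, or admits a bi-Lipschitz embedding into $Y$, then $X$ is crudely finitely representable in $Y$.
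\end{thm}

Thus every local property of Banach spaces is a metric property. A central example is cotype. A quasi-Banach space $X$ has \emph{cotype} $s$, $2\le s<\infty$, if there is $C$ such that
\[
\Big(\sum_{i=1}^m\Vert x_i\Vert^s\Big)^{1/s}\le C\,\E\Big\Vert\sum_{i=1}^m\varepsilon_i x_i\Big\Vert,\qquad m\in\N,\ x_1,\dots,x_m\in X,
\]
where the $\varepsilon_i$ are independent random signs. For Banach spaces, Mendel and Naor \cite{MN} found an equivalent inequality that involves only distances.

Without local convexity the calculus just described collapses. Extending work of Popov \cite{Popov}, Albiac and Ansorena \cite{AA} proved that every non-locally convex quasi-Banach space is the target of a continuous Riemann-integrable function which has unbounded averages and violates the fundamental theorem of calculus. With Wald \cite{AAW}, they showed that every such space contains a nowhere differentiable Lipschitz curve. These results dispose of the methods, but they do not decide whether Theorem~\ref{ribe} holds for Lipschitz isomorphisms (bijections that are Lipschitz in both directions with respect to the quasi-norms). The closest result is the following.

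\begin{thm}[Albiac and Kalton \cite{AK}]\label{ak}
There are separable quasi-Banach spaces that are Lipschitz isomorphic but not linearly isomorphic.
\end{thm}

Theorem~\ref{ak} concerns global structure. Its analogue for separable Banach spaces, where Theorem~\ref{ribe} is in force, has recently been announced \cite{OpenAI}. Likewise, the failure of Figiel's theorem found by Albiac, Ansorena and C\'uth \cite{AAC} concerns the linearization of a given isometry, and does not exclude other linear copies of its domain. Moreover, some local structure does survive. Recall that $Y$ is a \emph{$p$-Banach space}, $0<p\le1$, if its quasi-norm is complete and $\Vert\cdot\Vert^p$ is subadditive. If $X$ has a bi-Lipschitz embedding into such a space, then following the images of the partial sums gives $\Vert\sum x_i\Vert^p\le C\sum\Vert x_i\Vert^p$ in $X$. So $p$-convexity, and in particular local convexity, is a Lipschitz invariant.

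Our main theorem says that, in spite of this, any space at all can be hidden in a space of cotype $2$.

\begin{thm}\label{main}
Let $0<p<q\le1$, let $X\ne\{0\}$ be a $q$-Banach space, and let $\varepsilon>0$. There is a $p$-Banach space $Z$, separable if $X$ is, with the following properties.
\begin{enumerate}
\item[(i)] There is a bijection $\Psi\colon Z\to Z\oplus_p X$ such that $\Psi$ and $\Psi^{-1}$ are $(1+\varepsilon)$-Lipschitz.
\item[(ii)] $Z$ has cotype $2$.
\item[(iii)] An $r$-Banach space, $p<r\le1$, is crudely finitely representable in $Z$ if and only if it is crudely finitely representable in $\ell_p$.
\end{enumerate}
\end{thm}

By the Aoki--Rolewicz theorem, every quasi-Banach space can be renormed to be a $q$-Banach space for some $q$, so the theorem applies to all of them. For $X=c_0$ it gives, for each $p<1$, two Lipschitz isomorphic separable $p$-Banach spaces of which one has cotype $2$ and the other has no finite cotype. To our knowledge these are the first Lipschitz isomorphic spaces known to have different local structure. Part (iii) shows that the failure is not confined to cotype: every Banach space that is not crudely finitely representable in $\ell_p$ can be made to disappear locally by a Lipschitz isomorphism. One space can also serve for many $X$ at once.

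\begin{cor}\label{universal}
For each $0<p<1$ there is a separable $p$-Banach space $Z$ of cotype $2$ which contains an isometric copy of every separable metric space, and which is Lipschitz isomorphic to $Z\oplus X$ for every separable Banach space $X$ with the bounded approximation property.
\end{cor}

The Lipschitz class of this space contains $Z\oplus\ell_s$ for $2\le s<\infty$ as well as $Z\oplus c_0$, so it realizes every value of the optimal cotype. Also, an inequality between distances that holds in $Z$ holds in every separable metric space. Hence there is no counterpart of the Mendel--Naor theorem for $p$-Banach spaces. For comparison, the recent preprint \cite{Coarse} gives a Banach space of finite cotype that is universal for coarse and uniform embeddings. By Theorem~\ref{ribe}, no such Banach space is universal for bi-Lipschitz embeddings.

As in \cite{AK}, the examples are Lipschitz-free $p$-spaces. We need their definition with vector coefficients. Let $0<p\le q\le 1$ and let $(M,d)$ be a \emph{$q$-metric space}, which means that $d^q$ is a metric. Let $B$ be a $q$-Banach space. A \emph{$B$-valued molecule} is a finitely supported function $\mu\colon M\to B$ with $\sum_x\mu(x)=0$. Writing $\chi_x$ for the indicator function of $\{x\}$, put
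\begin{equation}\label{cost}
N(\mu)=\inf\Big\{\sum_{l}\Vert b_l\Vert^p d(x_l,y_l)^p : \mu=\sum_{l}b_l(\chi_{x_l}-\chi_{y_l})\Big\},
\end{equation}
where the sums are finite. The space $\F_p(M)$ is the completion of the real-valued molecules under the $p$-norm $N^{1/p}$. Fix a base point $0\in M$. Then $\delta(x)=\chi_x-\chi_0$ defines an isometric embedding of $M$ into $\F_p(M)$. Every Lipschitz map $f$ from $M$ into a $p$-Banach space with $f(0)=0$ has a \emph{linearization}, that is, an operator $T$ on $\F_p(M)$ with $T\delta=f$ and $\Vert T\Vert=\Lip(f)$. See \cite{AK,AACD} for these facts.

Godefroy and Kalton \cite{GK} proved, by averaging over a cube, that $\F_1(X)$ contains a linear isometric copy of $X$ whenever $X$ is a separable Banach space. For $p<1$ the local structure of free spaces turns out to be severely restricted.

\begin{thm}\label{free}
Let $0<p<q\le1$ and let $M$ be a $q$-metric space, for instance a metric space.
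\begin{enumerate}
\item[(i)] $\F_p(M)$ has cotype $2$, with a constant that depends only on $p$ and $q$.
\item[(ii)] If an $r$-Banach space, $p<r\le 1$, is crudely finitely representable in $\F_p(M)$, then it is crudely finitely representable in $\ell_p$.
\end{enumerate}
\end{thm}

The difficulty is that \eqref{cost} is a concave minimization problem, of the kind studied in branched transport \cite{BCM}, and linear functionals do not compute its value. We replace them by maps into $L_p$. For $f\colon M\to L_p(\Omega)$ and a $B$-valued molecule $\mu$ put
\[
\langle f,\mu\rangle=\sum_{x\in M}f(x)\mu(x)\in L_p(\Omega;B).
\]
It is immediate that $\Vert\langle f,\mu\rangle\Vert^p\le\Lip(f)^pN(\mu)$. All our results rest on the converse.

\begin{thm}\label{duality}
Let $0<p<q\le1$. There is a constant $C=C(p,q)$ with the following property. For every $q$-metric space $M$, every $q$-Banach space $B$ and every $B$-valued molecule $\mu$ on $M$, there are a finite measure space $\Omega$ and a $1$-Lipschitz map $f\colon M\to L_p(\Omega)$ such that
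\[
N(\mu)\le C\,\Vert\langle f,\mu\rangle\Vert_{L_p(\Omega;B)}^p .
\]
\end{thm}

For $p=q=1$ and $B=\R$ the corresponding statement is the Kantorovich--Rubinstein theorem. For $p=q=1$ and $B=\ell_2$ it is false, since it would give cotype $2$ to $\F_1(c_0)$.

In Section~\ref{technique} we construct the test functions, and in Section~\ref{proofs} we deduce the theorems. Several ingredients are borrowed. Partitions by balls with exponentially distributed radii go back to Linial and Saks \cite{LS} and Bartal \cite{Bartal}, and the number of cells that meet a small set is estimated for a related partition in \cite{MPVX}. Gathering masses at randomly sampled points is a standard device in network design \cite{GKR}. The use of stable variables in Theorem~\ref{free}(ii) comes from Nikishin--Maurey factorization theory \cite{Maurey}. The Lipschitz splitting of a free space along its barycenter map is taken from \cite{GK,AK}.

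All vector spaces are real. General background on quasi-Banach spaces can be found in \cite{KPR}.

\section{A technique for building test functions}\label{technique}

In this section $0<p<q\le1$, $(M,d)$ is a $q$-metric space and $B$ is a $q$-Banach space. We put
\[
\alpha=p/q\in(0,1),\qquad \rho=d^q,
\]
so that $\rho$ is a metric and $d^p=\rho^\alpha$. Distances, diameters and balls refer to $\rho$, and balls are closed.

Let $*$ be a point outside $M$. A \emph{charge} is a finitely supported $B$-valued function on $M$ or on $M\cup\{*\}$. Its \emph{weight}, and its image under a map $\sigma$ defined on its support, are
\[
W(\nu)=\sum_x\Vert\nu(x)\Vert^p,\qquad (\sigma_\#\nu)(y)=\sum_{\sigma(x)=y}\nu(x).
\]
Both $W$ and $N$ are subadditive, and $W(\sigma_\#\nu)\le W(\nu)$.

We will transport the masses of a molecule over longer and longer distances. At each scale the support splits into a sparse part and a crowded part. The sparse part is collected by a random partition, which also supplies a test function. The crowded part is merged, and loses almost all of its weight because $\alpha<1$. The two operations are governed by an integer $K\ge1$ through the quantities
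\begin{equation}\label{etabeta}
\eta=2K^{-(1-\alpha)/2},\qquad \beta=4\log(K+1)>1.
\end{equation}
The proof works because the gain $\eta$ is a power of $K$ while the loss $\beta$ is logarithmic.

\begin{lem}\label{crowd}
Let $\nu$ be a charge on $M$ with support $S$, and let $R>0$. There are a set $G\subseteq S$ and a map $\psi\colon S\to S$ such that:
\begin{enumerate}
\item[(i)] every ball of radius $2R$ in $M$ contains at most $K$ points of $G$;
\item[(ii)] $\rho(x,\psi(x))\le4R$ for all $x\in S$;
\item[(iii)] $\displaystyle\sum_{c\in S}\Big(\sum_{x\in S\setminus G,\ \psi(x)=c}\Vert\nu(x)\Vert^q\Big)^{\alpha}\le\eta\, W(\nu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Order $S$ linearly so that $\Vert\nu(x)\Vert$ is nonincreasing. Call $y$ a \emph{neighbor} of $x$ if $y$ strictly precedes $x$ and $\rho(x,y)\le4R$. Let $G$ be the set of points with fewer than $K$ neighbors. Among the points of $G$ in a ball of radius $2R$, the last one has all the others as neighbors. This gives (i).

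Let $T$ be a random subset of $S$ that contains each point independently with probability $K^{-1/2}$. Let $U$ be the set of points of $S\setminus G$ with no neighbor in $T$. Each point belongs to $U$ with probability at most
\[
(1-K^{-1/2})^K\le e^{-\sqrt K}\le K^{-1/2}.
\]
Let $\psi$ fix the points of $G\cup U$ and send every other point to one of its neighbors in $T$. Then (ii) holds.

For $A\subseteq S$ write $w(A)=\sum_{x\in A}\Vert\nu(x)\Vert^p$. For $c\in T$ let $S_c$ be the set of all $x\in S\setminus(G\cup U)$ with $\psi(x)=c$. If $x\in S_c$, then $\Vert\nu(x)\Vert^q\le\Vert\nu(c)\Vert^{q-p}\Vert\nu(x)\Vert^p$. Since $(q-p)\alpha=p(1-\alpha)$, we get
\[
\Big(\sum_{x\in S_c}\Vert\nu(x)\Vert^q\Big)^\alpha\le w(\{c\})^{1-\alpha}w(S_c)^\alpha .
\]
The sets $S_c$ are disjoint. By H\"older's inequality and the subadditivity of $t\mapsto t^\alpha$, the left side of (iii) is at most
\[
w(T)^{1-\alpha}W(\nu)^\alpha+w(U).
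\]
By Jensen's inequality, the expectation of this quantity is at most
\[
\big(K^{-(1-\alpha)/2}+K^{-1/2}\big)W(\nu)\le\eta\, W(\nu).
\]
So (iii) holds for some choice of $T$.
\end{proof}

Now let $G=\{c_1,\dots,c_m\}$ be a finite set that satisfies Lemma~\ref{crowd}(i). Put $\lambda=\log(K+1)/R$ and let $\xi_1,\dots,\xi_m$ be independent random radii with density
\begin{equation}\label{density}
(1+1/K)\lambda e^{-\lambda t},\qquad 0\le t\le R.
\end{equation}
For $x\in M$ let $\kappa(x)$ be the first $c_i$ such that $\rho(x,c_i)\le\xi_i$, and let $\kappa(x)=*$ if there is none.

\begin{lem}\label{carve}
The random map $\kappa\colon M\to G\cup\{*\}$ has the following properties.
\begin{enumerate}
\item[(i)] $\kappa(x)\ne*$ for $x\in G$, and $\rho(x,\kappa(x))\le R$ whenever $\kappa(x)\ne*$.
\item[(ii)] If $A\subseteq M$ is finite and nonempty, and $\diam A\le R/\beta$, then
\[
\E\card\kappa(A)\le1+\beta\diam(A)/R.
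\]
\item[(iii)] $\Prob(\kappa(x)\ne\kappa(y))\le\beta\rho(x,y)/R$ for all $x,y\in M$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is clear. Part (iii) is trivial if $\rho(x,y)>R/\beta$, and otherwise it is (ii) for $A=\{x,y\}$.

To prove (ii), let $\Delta=\diam A$ and $u_i=\rho(c_i,A)$. The $i$-th ball, with center $c_i$ and radius $\xi_i$, meets $A$ exactly when $\xi_i\ge u_i$, and it contains $A$ if $\xi_i\ge u_i+\Delta$. Say that it \emph{splits} $A$ if it meets $A$ without containing it. Let $s_i$ be the probability that it splits $A$, and $t_i$ the probability that it contains $A$.

If $u_i>R$, then $s_i=0$. The centers with $u_i\le R$ lie in a ball of radius $2R$, so there are at most $K$ of them. The density \eqref{density} is decreasing, and its value at $u\in[0,R]$ equals $\lambda(\Prob(\xi_i\ge u)+1/K)$. Hence, for these centers,
\[
s_i\le\Prob(u_i\le\xi_i<u_i+\Delta)\le\lambda\Delta\,(s_i+t_i+1/K).
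\]

Let $L$ be the number of indices $i$ such that the $i$-th ball splits $A$ and no earlier ball contains $A$. Besides the corresponding centers, $\kappa$ takes at most one value on $A$: the center of the first ball that contains $A$, or $*$ if there is no such ball. Thus $\card\kappa(A)\le L+1$. Put $h_i=\prod_{l<i}(1-t_l)$. Then $\sum_ih_it_i\le1$, and by independence
\[
\E L=\sum_ih_is_i\le\lambda\Delta\,(\E L+1+1).
\]
Since $\lambda\Delta\le1/4$, it follows that $\E L\le4\lambda\Delta=\beta\Delta/R$.
\end{proof}

We next fix the constants. Put
\[
\gamma=\frac{1+\alpha}2,\qquad\Lambda=(12\beta)^{1/(\gamma-\alpha)},\qquad\theta=\frac{3\beta}\Lambda .
\]
Then
\begin{equation}\label{param1}
\Lambda\ge12\beta,\qquad\Lambda^\alpha\theta\le\Lambda^\alpha\theta^\gamma=\frac{(3\beta)^\gamma}{12\beta}\le\frac14 .
\end{equation}
Since $\min\{\theta^i,\eta\}\le\theta^{\gamma i}\eta^{1-\gamma}$, we also have
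\begin{equation}\label{param2}
3\sum_{i=0}^\infty\Lambda^{\alpha(i+1)}\min\{\theta^i,\eta\}\le4\Lambda^\alpha\eta^{1-\gamma}\le\frac12,
\end{equation}
where the last inequality holds for large $K$ by \eqref{etabeta}. We fix such a $K$. Then $\eta<1$, and all these constants depend only on $\alpha$.

Let $\mu$ be a nonzero $B$-valued molecule with support $S$. Let $R_0>0$, put $R_k=\Lambda^kR_0$, and choose $n\ge1$ with $R_n\ge\diam S$. We define random molecules $\nu_0=\mu,\nu_1,\dots,\nu_n$, all supported in $S$.

Step $k$, for $0\le k<n$, is as follows. Apply Lemma~\ref{crowd} to $\nu_k$ and $R_k$ to get $G_k$ and $\psi_k$. Let $\kappa_k$ be the map of Lemma~\ref{carve} for $G_k$ and $R_k$, built from radii that are independent of the previous steps. Let $\nu_k'$ be the restriction of $\nu_k$ to the set $\{\kappa_k=*\}$, and put
\begin{equation}\label{step}
\nu_{k+1}=(\kappa_k)_\#(\nu_k-\nu_k')+(\psi_k)_\#\nu_k' .
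\end{equation}
The charge $\nu_k'$ vanishes on $G_k$, so Lemma~\ref{crowd}(iii) gives
\begin{equation}\label{merged}
W\big((\psi_k)_\#\nu_k'\big)\le\eta\,W(\nu_k).
\end{equation}

Each $\nu_k$ is the image of $\mu$ under a self-map of $S$, so it has finitely many possible values. For each $k$ and each of these values we fix $G_k$, its enumeration and $\psi_k$ in advance. The whole construction is then a measurable function of independent radii $\xi_{k,c}$, $0\le k<n$, $c\in S$, defined on a probability space $\Omega_0$. We write $\E_k$ and $\Prob_k$ for conditioning on the steps before step $k$.

The maps $\psi_k$ have no continuity, so we leave them out of the test functions. Define $\sigma_k\colon M\to M$ by
\[
\sigma_k(x)=\begin{cases}\kappa_k(x)&\text{if }\kappa_k(x)\ne*,\\ x&\text{if }\kappa_k(x)=*.\end{cases}
\]
With $e_k=(\psi_k)_\#\nu_k'-\nu_k'$, formula \eqref{step} becomes
\begin{equation}\label{step2}
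\nu_{k+1}=(\sigma_k)_\#\nu_k+e_k .
\end{equation}
For $0\le j\le k<n$ put
\[
\sigma_{j,k}=\sigma_{k-1}\circ\dots\circ\sigma_j,\qquad\tau_{j,k}=\kappa_k\circ\sigma_{j,k},
\]
where $\sigma_{k,k}$ is the identity. The point $\sigma_{j,k}(x)$ is determined before step $k$, lies in the finite set $S\cup\{x\}$, and satisfies
\begin{equation}\label{displacement}
\rho(x,\sigma_{j,k}(x))\le\sum_{i=j}^{k-1}R_i\le\frac{2R_k}\Lambda .
\end{equation}
Finally, set
\[
a_k=R_k^\alpha\,\E W(\nu_k),\qquad D_k=R_k^\alpha\,\E W\big((\tau_{0,k})_\#\mu\big).
\]
The numbers $a_k$ measure the cost of the transport, and the numbers $D_k$ are what the test functions detect.

\begin{lem}\label{process}
The construction has the following properties.
\begin{enumerate}
\item[(i)] $N(\mu)\le4\sum_{k=0}^na_k$.
\item[(ii)] For $0\le j\le k<n$ and $x,y\in M$,
\[
\Prob_j\big(\tau_{j,k}(x)\ne\tau_{j,k}(y)\big)\le\beta\,\theta^{k-j}\rho(x,y)/R_j .
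\]
\item[(iii)] With $C_0=10\beta+(1-\Lambda^{-\alpha})^{-1}$, for all $x,y\in M$,
\[
\sum_{k=0}^{n-1}R_k^\alpha\,\Prob\big(\tau_{0,k}(x)\ne\tau_{0,k}(y)\big)\le C_0\,\rho(x,y)^\alpha .
\]
\item[(iv)] For $0\le j<k<n$,
\[
\E W\big((\tau_{j+1,k})_\#e_j\big)\le3\min\{\theta^{k-j},\eta\}\,\E W(\nu_j).
\]
\item[(v)] $\sum_{k=0}^na_k\le2a_0+2\Lambda^\alpha\sum_{k=0}^{n-1}D_k$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) In \eqref{step} each mass $\nu_k(x)$ travels a distance at most $4R_k$. Hence $N(\nu_k-\nu_{k+1})\le(4R_k)^\alpha W(\nu_k)$. For any $x_0\in S$ we have $\nu_n=\sum_x\nu_n(x)(\chi_x-\chi_{x_0})$, so $N(\nu_n)\le R_n^\alpha W(\nu_n)$. Add these inequalities and take expectations.

(ii) If $\kappa_i(x)=\kappa_i(y)$, then $\rho(\sigma_i(x),\sigma_i(y))$ is either $0$ or $\rho(x,y)$. In every case it is at most $\rho(x,y)+2R_i$. By Lemma~\ref{carve}(iii),
\[
\E_i\,\rho(\sigma_i(x),\sigma_i(y))\le(1+2\beta)\rho(x,y)\le3\beta\rho(x,y).
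\]
Successive conditioning gives
\[
\E_j\,\rho(\sigma_{j,k}(x),\sigma_{j,k}(y))\le(3\beta)^{k-j}\rho(x,y).
\]
One more application of Lemma~\ref{carve}(iii), at step $k$, bounds the probability in (ii) by $\beta(3\beta)^{k-j}\rho(x,y)/R_k$. This is the asserted estimate.

(iii) Let $t=\rho(x,y)>0$, and let $j\ge0$ be the least integer with $R_j\ge t$. The terms with $k<j$ have $R_k<t$, so they add up to at most $(1-\Lambda^{-\alpha})^{-1}t^\alpha$. If $j\ge n$ we are done. Otherwise $\rho(\sigma_{0,j}(x),\sigma_{0,j}(y))\le5t$. Indeed, this is trivial for $j=0$, and for $j\ge1$ it follows from \eqref{displacement} and $R_j/\Lambda<t$. Since $\tau_{0,k}=\tau_{j,k}\circ\sigma_{0,j}$, part (ii) and \eqref{param1} show that the terms with $k\ge j$ add up to at most
\[
5\beta\,t\,R_j^{\alpha-1}\sum_{i=0}^\infty(\Lambda^\alpha\theta)^i\le10\beta\,t^\alpha .
\]

(iv) The charge $e_j$ is determined before step $j+1$, and
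\[
e_j=\sum_{x\in\supp\nu_j'}\nu_j(x)\,(\chi_{\psi_j(x)}-\chi_x).
\]
By (ii), the conditional probability that $\tau_{j+1,k}$ separates $x$ from $\psi_j(x)$ is at most
\[
\beta\,\theta^{k-j-1}\frac{4R_j}{R_{j+1}}=\frac43\,\theta^{k-j}.
\]
The image of the corresponding summand has weight $2\Vert\nu_j(x)\Vert^p$ if the two points are separated, and is zero otherwise. This proves the bound with $3\theta^{k-j}$.

For the other bound, consider the nonempty sets of the form
\[
A_c=\{x\in\supp\nu_j':\psi_j(x)=c\}.
\]
Each has diameter at most $8R_j\le8R_k/\Lambda$. By \eqref{displacement} and \eqref{param1}, the set $\sigma_{j+1,k}(A_c)$ has diameter at most $12R_k/\Lambda\le R_k/\beta$. This set is determined before step $k$, so Lemma~\ref{carve}(ii) gives $\E_k\card\tau_{j+1,k}(A_c)\le2$. On the other hand, the $q$-triangle inequality in $B$ yields
\[
W\big((\tau_{j+1,k})_\#\nu_j'\big)\le\sum_c\card\tau_{j+1,k}(A_c)\,\Big(\sum_{x\in A_c}\Vert\nu_j(x)\Vert^q\Big)^\alpha .
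\]
The sets $A_c$ miss $G_j$. By Lemma~\ref{crowd}(iii), the right side therefore has expectation at most $2\eta\,\E W(\nu_j)$. By \eqref{merged}, the image of $(\psi_j)_\#\nu_j'$ under $\tau_{j+1,k}$ has weight at most $\eta W(\nu_j)$. Adding the two estimates gives the bound with $3\eta$.

(v) The charge $(\kappa_k)_\#(\nu_k-\nu_k')$ is the restriction of $(\kappa_k)_\#\nu_k$ to $M$. So \eqref{step} and \eqref{merged} give
\[
W(\nu_{k+1})\le W\big((\kappa_k)_\#\nu_k\big)+\eta\,W(\nu_k).
\]
Iterating \eqref{step2} and then applying $\kappa_k$, we obtain
\[
(\kappa_k)_\#\nu_k=(\tau_{0,k})_\#\mu+\sum_{j=0}^{k-1}(\tau_{j+1,k})_\#e_j .
\]
Take expectations of the weights, use (iv), and multiply by $R_{k+1}^\alpha$. As $\eta=\min\{\theta^0,\eta\}$, the result is
\[
a_{k+1}\le\Lambda^\alpha D_k+3\sum_{j=0}^k\Lambda^{\alpha(k-j+1)}\min\{\theta^{k-j},\eta\}\,a_j .
\]
Summing over $0\le k<n$ and using \eqref{param2},
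\[
\sum_{k=0}^na_k\le a_0+\Lambda^\alpha\sum_{k=0}^{n-1}D_k+\frac12\sum_{k=0}^na_k .
\]
All the terms are finite, and (v) follows.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We prove the results in the reverse order of their statements.

\begin{proof}[Proof of Theorem~\ref{duality}]
We may assume that $N(\mu)>0$. Carry out the construction of Section~\ref{technique} with $R_0$ so small that $a_0=R_0^\alpha W(\mu)\le N(\mu)/16$. Parts (i) and (v) of Lemma~\ref{process} give $N(\mu)\le8a_0+8\Lambda^\alpha\sum_kD_k$, and hence
\begin{equation}\label{ND}
N(\mu)\le16\Lambda^\alpha\sum_{k=0}^{n-1}D_k .
\end{equation}

Let $\Omega=\Omega_0\times\{0,\dots,n-1\}\times(S\cup\{*\})$, with counting measure on the last two factors. Define $g\colon M\to L_p(\Omega)$ by
\[
g(x)(\omega,k,c)=\begin{cases}R_k^{1/q}&\text{if $\tau_{0,k}(x)=c$ at the sample point $\omega$},\\0&\text{otherwise}.\end{cases}
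\]
The value of $\langle g,\mu\rangle$ at $(\omega,k,c)$ is $R_k^{1/q}\,((\tau_{0,k})_\#\mu)(c)$. Therefore
\[
\Vert\langle g,\mu\rangle\Vert_{L_p(\Omega;B)}^p=\sum_{k=0}^{n-1}D_k .
\]
By Lemma~\ref{process}(iii),
\[
\Vert g(x)-g(y)\Vert_p^p=2\sum_{k=0}^{n-1}R_k^\alpha\,\Prob\big(\tau_{0,k}(x)\ne\tau_{0,k}(y)\big)\le2C_0\,d(x,y)^p .
\]
So $f=(2C_0)^{-1/p}g$ is $1$-Lipschitz, and \eqref{ND} is the desired inequality with $C=32\,C_0\Lambda^\alpha$.
\end{proof}

Vector coefficients allow us to handle any finite family in $\F_p(M)$ with a single operator. From now on $L_p$ stands for the $L_p$-space of a finite measure, which may change from one occurrence to another.

\begin{lem}\label{simultaneous}
Let $0<p<q\le1$ and $p<s<\infty$. There is $C_1=C_1(p,q,s)$ such that, for every $q$-metric space $M$ and all $\mu_1,\dots,\mu_m\in\F_p(M)$, some linear contraction $T\colon\F_p(M)\to L_p$ satisfies
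\begin{equation}\label{simult}
\Big(\sum_{i=1}^m\Vert\mu_i\Vert^s\Big)^{1/s}\le C_1\Big\Vert\Big(\sum_{i=1}^m|T\mu_i|^s\Big)^{1/s}\Big\Vert_p .
\end{equation}
\end{lem}

\begin{proof}
Replacing $q$ by $\min\{q,s\}$, we may assume that $B=\ell_s^m$ is a $q$-Banach space. Suppose first that the $\mu_i$ are molecules, and let $\mu=(\mu_1,\dots,\mu_m)$. A representation $\mu=\sum_lb_l(\chi_{x_l}-\chi_{y_l})$ gives
\[
\Vert\mu_i\Vert^p\le\sum_l|b_l(i)|^pd(x_l,y_l)^p,\qquad 1\le i\le m.
\]
By the triangle inequality in $\ell_{s/p}^m$,
\[
\Big(\sum_i\Vert\mu_i\Vert^s\Big)^{p/s}\le\sum_l\Vert b_l\Vert_s^p\,d(x_l,y_l)^p .
\]
So the left side is at most $N(\mu)$. Take $f$ from Theorem~\ref{duality} and let $T$ be the linearization of $f-f(0)$. Then $\langle f,\mu\rangle=(T\mu_1,\dots,T\mu_m)$, and \eqref{simult} follows.

If each $\mu_i$ is replaced by $\mu_i'$, then the $p$-th powers of the two quasi-norms in \eqref{simult} change by at most $\sum_i\Vert\mu_i-\mu_i'\Vert^p$, whatever the contraction $T$ is. Since molecules are dense, the general case follows after doubling the constant.
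\end{proof}

\begin{proof}[Proof of Theorem~\ref{free}]
(i) Given $\mu_1,\dots,\mu_m\in\F_p(M)$, take $T$ from Lemma~\ref{simultaneous} with $s=2$. Khintchine's inequality provides a constant $A_p$ such that $(\sum|t_i|^2)^{p/2}\le A_p^p\,\E|\sum\varepsilon_it_i|^p$ for all scalars $t_i$. By Fubini's theorem and Jensen's inequality,
\[
\Big(\sum_i\Vert\mu_i\Vert^2\Big)^{1/2}\le C_1A_p\Big(\E\Big\Vert T\sum_i\varepsilon_i\mu_i\Big\Vert_p^p\Big)^{1/p}\le C_1A_p\,\E\Big\Vert\sum_i\varepsilon_i\mu_i\Big\Vert .
\]

(ii) Let $V$ be a finite-dimensional subspace of $\F_p(M)$ that is $A$-isomorphic to an $r$-Banach space. Then
\begin{equation}\label{rconvex}
\Big\Vert\sum_iv_i\Big\Vert\le A\Big(\sum_i\Vert v_i\Vert^r\Big)^{1/r},\qquad v_i\in V.
\end{equation}
Since $L_p$ is finitely representable in $\ell_p$, it suffices to embed $V$ into $L_p$ with a distortion that depends only on $p$, $q$, $r$ and $A$.

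Fix $p<s<t<r$. Let $v_1,\dots,v_m$ be unit vectors of $V$, and let $\lambda_1,\dots,\lambda_m\ge0$ have sum $1$. Apply Lemma~\ref{simultaneous} to the vectors $\lambda_i^{1/s}v_i$. For the resulting contraction $T$ put
\[
g_u=\Big(\sum_i\lambda_i|Tv_i|^u\Big)^{1/u},\qquad u>0.
\]
Then $\Vert g_s\Vert_p\ge1/C_1$.

We now bound $\Vert g_t\Vert_p$ from above. Let $(\zeta_i)$ and $(\zeta_i')$ be independent symmetric random variables, $t$-stable and $r$-stable respectively, normalized so that $\E|\zeta_i|^p=\E|\zeta_i'|^p=1$. For all scalars $b_i$,
\[
\E\Big|\sum_ib_i\zeta_i\Big|^p=\Big(\sum_i|b_i|^t\Big)^{p/t},\qquad\E\Big|\sum_ib_i\zeta_i'\Big|^p=\Big(\sum_i|b_i|^r\Big)^{p/r}.
\]
These identities, \eqref{rconvex} and Jensen's inequality give
\begin{align*}
\Vert g_t\Vert_p^p&=\E\Big\Vert T\sum_i\lambda_i^{1/t}\zeta_iv_i\Big\Vert_p^p
\le A^p\,\E\Big(\sum_i|\lambda_i^{1/t}\zeta_i|^r\Big)^{p/r}\\
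&=A^p\,\E\Big|\sum_i\lambda_i^{1/t}\zeta_i\zeta_i'\Big|^p
=A^p\,\E\Big(\sum_i\lambda_i|\zeta_i'|^t\Big)^{p/t}
\le A^p\big(\E|\zeta_1'|^t\big)^{p/t}.
\end{align*}
The last moment is finite because $t<r$.

Define $\vartheta\in(0,1)$ by $1/s=\vartheta/p+(1-\vartheta)/t$. H\"older's inequality gives first $g_s\le g_p^\vartheta g_t^{1-\vartheta}$ and then $\Vert g_s\Vert_p\le\Vert g_p\Vert_p^\vartheta\Vert g_t\Vert_p^{1-\vartheta}$. Hence
\begin{equation}\label{weighted}
\sum_i\lambda_i\Vert Tv_i\Vert_p^p=\Vert g_p\Vert_p^p\ge c,
\end{equation}
where $c>0$ depends only on $p$, $q$, $r$ and $A$.

Choose the vectors $v_i$ to form a $c/4$-net of the unit sphere of $V$ for the metric $\Vert v-v'\Vert^p$. Let $\mathcal C\subseteq\R^m$ be the set of all vectors $(\Vert Tv_i\Vert_p^p)_{i=1}^m$, where $T$ runs over the contractions from $V$ into $L_p$-spaces. This set is convex, as one sees from the direct sums $u^{1/p}T\oplus_p(1-u)^{1/p}T'$, $0\le u\le1$. If $\mathcal C$ missed $[c/2,\infty)^m$, a separating hyperplane would provide weights $\lambda_i\ge0$ with sum $1$ such that $\sum_i\lambda_iz_i\le c/2$ for all $z\in\mathcal C$. This contradicts \eqref{weighted}. So some contraction $T$ satisfies $\Vert Tv_i\Vert_p^p\ge c/2$ for all $i$. Then $\Vert Tv\Vert_p^p\ge c/4$ on the unit sphere of $V$, as required.
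\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Q\colon\F_p(X)\to X$ be the linearization of the identity of $X$. Fix $0<\lambda<1$ with $(1+\lambda)/(1-\lambda)\le(1+\varepsilon)^p$. Let $F$ be the space $\F_p(X)$ and $Y$ the space $X\oplus\ker Q$, with the $p$-norms given by
\[
\Vert\mu\Vert_F^p=\Vert Q\mu\Vert^p+\lambda\Vert\mu\Vert^p,\qquad\Vert(x,v)\Vert_Y^p=\Vert x\Vert^p+\lambda\Vert v\Vert^p .
\]
The first is equivalent to the original $p$-norm of $\F_p(X)$. We take $Z=\ell_p(F)$, which is separable if $X$ is.

(i) The map $\Phi(x,v)=\delta(x)+v$ is a bijection from $Y$ onto $F$ with $\Phi(0)=0$. Its inverse is $\mu\mapsto(Q\mu,\mu-\delta(Q\mu))$. For $y=(x,v)$ and $y'=(x',v')$,
\[
\Vert\Phi(y)-\Phi(y')\Vert_F^p=\Vert x-x'\Vert^p+\lambda\Vert\delta(x)-\delta(x')+v-v'\Vert^p .
\]
This differs from $\Vert y-y'\Vert_Y^p$ by at most $\lambda\Vert x-x'\Vert^p$. Therefore
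\[
(1-\lambda)\Vert y-y'\Vert_Y^p\le\Vert\Phi(y)-\Phi(y')\Vert_F^p\le(1+\lambda)\Vert y-y'\Vert_Y^p .
\]
Applying $\Phi$ in each coordinate gives a bijection $\widetilde\Phi\colon\ell_p(Y)\to Z$ with the same bounds. Shifting the $X$-coordinates gives a linear isometry $J$ from $\ell_p(Y)$ onto $\ell_p(Y)\oplus_pX$. The map
\[
\Psi=(\widetilde\Phi\oplus\mathrm{Id}_X)\circ J\circ\widetilde\Phi^{-1}
\]
satisfies (i).

(ii) and (iii). For a vector $x$, write $x\mathbf e_n$ for the sequence with $x$ in the $n$-th place and zeros elsewhere. Consider the $q$-metric space
\[
M=\{x\mathbf e_n:x\in X,\ n\in\N\}\subseteq\ell_q(X).
\]
The map $x\mathbf e_n\mapsto\delta(x)\mathbf e_n$ is $2^{1/p}$-Lipschitz from $M$ into $\ell_p(\F_p(X))$, so it has a bounded linearization on $\F_p(M)$. Conversely, each map $x\mapsto\delta(x\mathbf e_n)$ linearizes to a contraction from $\F_p(X)$ into $\F_p(M)$. Together these define a contraction from $\ell_p(\F_p(X))$ into $\F_p(M)$. The two operators are inverse to each other on generating sets. Hence $Z$ is isomorphic to $\F_p(M)$.

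Now Theorem~\ref{free} gives (ii) and the ``only if'' part of (iii). The ``if'' part holds because $Z$ contains $\ell_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{universal}]
By theorems of Pe{\l}czy\'nski \cite{Pel69,Pel71}, there is a separable Banach space $U$ such that every separable Banach space $X$ with the bounded approximation property is isomorphic to a complemented subspace of $U$. For every such $X$, writing $U\simeq X\oplus X'$ shows that $\ell_2(U)\oplus X\simeq\ell_2(U)$.

Apply Theorem~\ref{main} to $X_0=\ell_2(U)\oplus_2C[0,1]$ with $q=1$. Then $Z\oplus X$ is Lipschitz isomorphic to $Z\oplus X_0\oplus X\simeq Z\oplus X_0$, which is Lipschitz isomorphic to $Z$. In the notation of the previous proof, $(1+\lambda)^{-1/p}\delta$ embeds $X_0$ isometrically into $F$, and hence into $Z$. By the Banach--Mazur theorem, $C[0,1]$ contains every separable metric space isometrically.
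\end{proof}

\begin{rem}
Theorem~\ref{free} also shows that the defects of averages found in \cite{AA} cannot be avoided by some better smoothing procedure. Let $g\colon[-1,1]^n\to\F_p(\ell_\infty^n)$ be $L$-Lipschitz for the sup norm and differentiable almost everywhere, and suppose that $\Vert g(x)-\delta(x)\Vert\le1/2$ for all $x$. Then $L\ge c_p\sqrt n$, where $c_p>0$ depends only on $p<1$.

Indeed, $h=Qg$ is a Lipschitz map into $\ell_\infty^n$ with $\Vert h(x)-x\Vert_\infty\le1/2$. By the scalar fundamental theorem of calculus, each $\partial_ih_i$ has mean at least $1/2$ over the cube. So at some point of differentiability $\sum_i\Vert\partial_ig\Vert\ge\sum_i\partial_ih_i\ge n/2$. At that point $\Vert\sum_i\varepsilon_i\partial_ig\Vert\le L$ for all signs, and cotype $2$ gives the claim. For $p=1$, averaging produces such a function $g$ with $L=1$.
\end{rem}

\begin{rem}
For $X=c_0$, Theorem~\ref{main} is optimal in two respects. One cannot take $p=1$, by Theorem~\ref{ribe}. One cannot take $\varepsilon=0$, because surjective isometries between real quasi-Banach spaces are affine \cite{Rolewicz}. On the other hand, our proofs use the strict inequality $p<q$ throughout. We do not know whether $\F_p(M)$ has cotype $2$ when $M$ is only assumed to be a $p$-metric space.
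\end{rem}

\end{document}
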